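\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\A{\mathcal{A}}
\def\O{\mathcal{O}}
\def\e{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title{On the Energy Scaling of the Frame-Indifferent Two-Well Problem in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We minimize the singularly perturbed elastic energy
$$E_\e[u]:=\int_\Omega\left(\dist^2(\nabla u,\K)+\e^2|\nabla^2u|^2\right)dx,\qquad \Omega\subset\R^3,$$
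subject to $u=Fx$ on $\partial\Omega$. Here $\K=SO(3)A\cup SO(3)B$ consists of two compatible wells of equal determinant. When $F$ is a first order laminate, the minimum has order $\e^{2/3}$. The remaining points of the quasiconvex hull of $\K$ are second order laminates, for which nested branching suggests the order $\e^{1/2}$. We prove that for all such $F$ the minimum is $O(\e^\sigma)$ for every $\sigma<2/3$, while its ratio to $\e^{2/3}$ tends to infinity. The scaling exponent is therefore $2/3$ on the whole hull outside $\K$, but a power law holds only for first order laminates. The same is true for a geometrically nonlinear phase field model in which the strain is coupled to an order parameter.
\end{abstract}

\noindent\textbf{Key words:} two-well problem, scaling laws, nonlinear elasticity, phase field models

\noindent\textbf{AMS Classifications:} 74N15, 74G65, 49J45

\section{Introduction}

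A crystal with two stress-free variants can accommodate an imposed deformation by mixing them on a fine scale. Some deformations are reached by parallel twins, and others require twins within twins. Elasticity predicts which deformations can be reached \cite{BJ}. The fineness of the mixture, and the energy stored in it, are decided by competition with the energy of the interfaces. We study this competition for two variants, keeping all three space dimensions and full frame indifference.

Let $A,B\in\R^{3\times3}$ satisfy $\det A=\det B>0$, and suppose that the wells $SO(3)A$ and $SO(3)B$ are distinct and rank-one connected. After a linear change of variables (see Remark \ref{rmk:normal}), their union is
\begin{equation}\label{wells}
\K:=SO(3)U_{-\gamma}\cup SO(3)U_\gamma,\qquad U_c:=I+c\,e_2\otimes e_1,
\end{equation}
for some $\gamma>0$. On a bounded Lipschitz domain $\Omega\subset\R^3$ we consider
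\begin{align}
E_\e[u,\Omega]&:=\int_\Omega\left(\dist^2(\nabla u,\K)+\e^2|\nabla^2u|^2\right)dx,\label{E}\\
I_\e[u,c,\Omega]&:=\int_\Omega\left(f(c)+\e^2|\nabla c|^2+\dist^2(\nabla u,SO(3)U_c)\right)dx.\label{I}
\end{align}
In (\ref{I}) the order parameter $c$ takes values in a compact interval $J\supset[-\gamma,\gamma]$. The function $f:J\to[0,\infty)$ is continuous, vanishes exactly at $\pm\gamma$, and satisfies $f(c)\le C(|c|-\gamma)^2$. Up to a factor $\e$, the functional $I_\e$ is a geometrically nonlinear counterpart of the battery energy analyzed by Stinson \cite{St}.

When the energy is of order $\e$, the microstructure consists of flat interfaces. This rests on the rigidity theorem of Dolzmann and M\"uller \cite{DM}. In the plane, the corresponding $\Gamma$-limits were found by Conti and Schweizer \cite{CS1,CS2} for second gradient energies, and in \cite{St} for an order parameter coupled to linear elasticity. Affine boundary conditions force a larger energy. Kohn and M\"uller \cite{KM} discovered that twins then branch near the boundary, at a cost of order $\e^{2/3}$. This exponent persists in geometrically linear theories (see Capella and Otto \cite{CO}, and Conti and Misiats \cite{CM} for general domains). Chan and Conti \cite{CC} established it for the planar frame-indifferent problem with first order laminate boundary data.

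Data which require twins within twins behave differently. Nesting one branched laminate in another leads to the exponent $1/2$. R\"uland and Tribuzio proved that this exponent is optimal for second order data in a model without frame indifference \cite{RT1} and in the geometrically linear cubic-to-tetragonal problem \cite{RT2}.

For frame-indifferent wells, the question of scaling for second order data was raised by Lorent \cite{Lo} and by Della Porta and R\"uland \cite{DR}, both in the plane. There the question is tied to the regularity of the stress-free solutions of M\"uller and \v{S}ver\'ak \cite{MS}; see \cite{RTZ}. In three dimensions the wells (\ref{wells}) share an unstretched axis, and no stress-free solutions with such boundary data exist. To our knowledge the scaling exponent has remained open in this case.

To state our results, we set, for $F'\in\R^{2\times2}$,
\begin{equation}\label{m}
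m_1(F'):=1+\gamma^2-|F'e_1|^2,\qquad m_2(F'):=1-|F'e_2|^2,
\end{equation}
and $\U:=\{F'\in SL(2):m_1(F')>0,\ m_2(F')>0\}$. Ball and James \cite{BJ} showed that the quasiconvex hull of $\K$ is
\begin{equation}\label{hull}
\K^{qc}=\{R\operatorname{diag}(F',1):R\in SO(3),\ F'\in\overline\U\}.
\end{equation}
The set $\K^{(1)}$ of first order laminates is the part of $\K^{qc}$ where $m_1m_2=0$. All other points of $\K^{qc}$ are second order laminates.

\begin{thm}\label{main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, let $F\in\K^{qc}\setminus\K$, and for $\e\in(0,1)$ set
$$\mathcal E(\e):=\inf\{E_\e[u,\Omega]:u\in H^2(\Omega,\R^3),\ u=Fx\text{ on }\partial\Omega\}.$$
\begin{enumerate}[label=\roman*)]
\item If $F\in\K^{(1)}$, then $C^{-1}\e^{2/3}\le\mathcal E(\e)\le C\e^{2/3}$ for all small $\e$.
\item If $F\notin\K^{(1)}$, then
$$\lim_{\e\to0}\e^{-2/3}\mathcal E(\e)=\infty\qquad\text{and}\qquad\mathcal E(\e)\le C_\sigma\e^\sigma\quad\text{for every }\sigma<2/3.$$
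\end{enumerate}
\end{thm}

\begin{thm}\label{mainPF}
Both conclusions of Theorem \ref{main} are also true for the infimum of $I_\e[u,c,\Omega]$ over all $u\in H^1(\Omega,\R^3)$ with $u=Fx$ on $\partial\Omega$ and all $c\in H^1(\Omega,J)$.
\end{thm}

Part i) follows the lines of \cite{KM,CC} and is included to complete the classification. Part ii) is the new result. We do not determine the exact growth of $\e^{-2/3}\mathcal E(\e)$, and we do not treat wells of different determinants.

Section \ref{sec:prelim} compares the two functionals and describes the geometry of $\U$. Sections \ref{sec:compact} and \ref{sec:liminf} prove the lower bounds by a compactness argument on the length scale $\e^{1/3}$. In Section \ref{sec:slices} we construct a deformation of a cube, affine on its boundary, whose horizontal slices are stress-free and whose vertical derivative is square integrable. Compressing it to horizontal period $h$ gives the energy $h^2+(\e/h)^s$ for any $s<1$. This yields the upper bound in Section \ref{sec:limsup}.

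As in \cite{St}, the phase in $I_\e$ is an independent unknown, whose intermediate values cost no elastic energy. For the lower bounds, compactness is first obtained for $c$ and then transferred to $u$, following \cite{St}. For the upper bound, we first solve the problem with $c$ free and only afterwards make $c$ pure. The phase and the deformation are adjusted separately in thin layers, so that the pieces have affine boundary values and can be pasted together. Estimating an iteration by weighted sums over its cells follows R\"uland, Zillinger, and Zwicknagl \cite{RZZ} and \cite{DR}. The passage from fractional regularity to energy bounds follows \cite{RTZ}.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. A subscript $s$ indicates that the constant depends on $s\in(0,1)$. Cubes are open with edges parallel to the axes, and $Q:=(0,1)^3$. A family of sets \emph{exhausts} $D$ if its members are disjoint subsets of $D$ which cover it up to a null set.

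Suppose $D\subset\R^3$ is open and convex, has diameter $\lesssim a$, and lies between two parallel planes at distance $b\le a$. The number of its Whitney cubes of side $\rho$ is $\lesssim a^2/\rho^2$. Hence their sides $\rho_k$ satisfy
\begin{equation}\label{whitney}
\rho_k\le b,\qquad\sum_k\rho_k^{3-s}\lesssim_sa^2b^{1-s}.
\end{equation}
The same count shows that this sum is finite for a bounded Lipschitz domain.

\begin{remark}\label{rmk:normal}
If $RB-A$ has rank one for some $R\in SO(3)$ and $\det A=\det B$, then $RB=(I+a\otimes n)A$ with $a\cdot n=0$. Thus $RB=\bar RU_{2\gamma}\bar R^TA$ for a rotation $\bar R$ and some $\gamma>0$. Multiplication on the right by $A^{-1}\bar RU_{-\gamma}$ transforms the wells into (\ref{wells}). The corresponding change of variables alters $E_\e$ by bounded factors.
\end{remark}

\begin{lem}\label{lem:compare}
For every $u\in H^2(\Omega,\R^3)$ there is $c\in H^1(\Omega,J)$ with $I_\e[u,c,\Omega]\lesssim E_\e[u,\Omega]$.
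\end{lem}
\begin{proof}
Fix a Lipschitz map $\Pi:\R^{3\times3}\to[-\gamma,\gamma]$ equal to $\pm\gamma$ on $SO(3)U_{\pm\gamma}$. Then
$$f(\Pi(G))+\dist^2(G,SO(3)U_{\Pi(G)})\lesssim\dist^2(G,\K)$$
for all $G$, and we take $c:=\Pi(\nabla u)$.
\end{proof}

Consequently it suffices to prove the lower bounds for $I_\e$ and the upper bounds for $E_\e$.

The rest of this section concerns $2\times2$ matrices. We use $U_c$ also for its upper left block, and set $\K':=SO(2)U_{-\gamma}\cup SO(2)U_\gamma$ and $\alpha:=m_1+m_2$. The functions $m_i$ are concave and invariant under rotations on the left. Since $(Fe_1\cdot Fe_2)^2=|Fe_1|^2|Fe_2|^2-1$ on $SL(2)$, we have
\begin{equation}\label{alpha}
\alpha\approx\dist(\cdot,\K')\quad\text{on }\overline\U.
\end{equation}
The linear map
\begin{equation}\label{swap}
(Fe_1,Fe_2)\mapsto\big((1+\gamma^2)^{1/2}Fe_2,\ -(1+\gamma^2)^{-1/2}Fe_1\big)
\end{equation}
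is a right multiplication. It preserves $\K'$ and $\U$, and it exchanges the faces $\{m_1=0\}$ and $\{m_2=0\}$ of $\overline\U$.

For $\A\subset\U$, define its \emph{star} by
$$\St(\A):=\{(1-\lambda)W+\lambda G:\ W\in\K',\ G\in\A,\ \rank(G-W)=1,\ 0<\lambda\le1\}.$$
The determinant is affine on rank-one lines, and $m_i((1-\lambda)W+\lambda G)\ge\lambda m_i(G)$. Therefore $\St(\A)\subset\U$. For compact $\A$ we have $\alpha((1-\lambda)W+\lambda G)\approx\lambda$.

\begin{lem}\label{lem:star}
The following hold.
\begin{enumerate}[label=\roman*)]
\item For $F\in\U$ and $W_0\in\K'$ there is $W\in SO(2)W_0$ with $\rank(F-W)=1$ and $|F-W|\lesssim|F-W_0|$. In particular $\A\subset\St(\A)$.
\item Let $\A\subset\U$ be compact, $G\in\A$, $W\in\K'$, $\rank(G-W)=1$, and $\lambda\in(0,1]$. If $F\in SL(2)$ satisfies $|F-(1-\lambda)W-\lambda G|\le\eta\lambda$, with $\eta$ small depending on $\A$, then $F\in\St(\{G'\})$ for some $G'\in\U$ with $|G'-G|\le C_\A\eta$. In particular, stars of open subsets of $\U$ are open in $SL(2)$.
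\item For each $\kappa>0$, the set $\{F\in\U:\min_im_i(F)\ge\alpha(F)/\kappa\}$ lies in the star of a compact subset of $\U$.
\item For each $G_0\in\U$ we have $\St(\St(SO(2)G_0))=\U$.
\end{enumerate}
\end{lem}
\begin{proof}
i) As $\det F=\det W_0$, there is a unit vector $e$ with $|Fe|=|W_0e|$. Take $W:=RW_0$, where $R$ rotates $W_0e$ to $Fe$.

ii) Write $G-W=d\otimes n$ with $|n|=1$, and let $e\perp n$ be a unit vector. Since $\det G=\det W$, the vector $d$ is parallel to $We$, so $|We\cdot d|\gtrsim1$. For $e':=e+\tau n$ we have
$$\lambda^{-1}\big(|Fe'|^2-|We'|^2\big)=2\tau\,We\cdot d+O(\tau^2+\eta),$$
which vanishes for some $|\tau|\lesssim\eta$. The rotation $R$ taking $We'$ to $Fe'$ satisfies $|R-I|\lesssim\lambda\eta$. Set $W':=RW$ and $G':=W'+(F-W')/\lambda$. Then $G'-W'$ annihilates $e'$, $\det G'=1$, and $|G'-G|\lesssim\eta$.

iii) By i) and (\ref{alpha}), there is $W\in\K'$ rank-one connected to $F$ with $|F-W|\le C\alpha(F)$. Let $\alpha_0:=(2\kappa C^2)^{-1}$, $\Lambda:=\max\{1,\alpha_0/\alpha(F)\}$, and $G:=W+\Lambda(F-W)$. Then
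$$m_i(G)=\Lambda m_i(F)-\Lambda(\Lambda-1)|(F-W)e_i|^2\ge\frac{\alpha_0}{2\kappa}.$$

iv) Let $F\in\U$. We claim that $F$ lies on a rank-one segment from some $W\in\K'$ to some $G$ with $m_2(G)=0<m_1(G)$. The function
$$\xi\mapsto|F(e_1-\xi e_2)|^2-|U_{-\gamma}(e_1-\xi e_2)|^2$$
is negative at $\xi=0$. It is positive at $\xi=-\gamma$, because $|F(e_1+\gamma e_2)|\ge1/|Fe_2|>1$. Choose a zero $\xi\in(-\gamma,0)$, let $e:=e_1-\xi e_2$, and take $W\in SO(2)U_{-\gamma}$ with $We=Fe$.

The matrices $G\in SL(2)$ with $Ge=Fe$ form a rank-one line, parametrized by $b(G):=Fe\cdot Ge_2$. On this line $|Ge_2|^2=(1+b(G)^2)/|Fe|^2$. Since $b(W)=-\gamma-\xi$ and $|Fe_2|<|We_2|=1$, we get $|b(F)|<\gamma+\xi$. The matrix $G$ with $b(G)=\gamma+\xi$ has $|Ge_2|=1$ and $Ge_1\cdot Ge_2=\gamma+2\xi\in(-\gamma,\gamma)$. This proves the claim. By (\ref{swap}), there is also such a segment ending at some $G'$ with $m_1(G')=0<m_2(G')$.

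In the coordinates $(Fe_1\cdot Fe_2,|Fe_2|^2)$, the quotient of $\overline\U$ by rotations is a convex planar region. Its boundary consists of the two faces, which meet at the two wells. By i), $G_0$ is joined to both wells by rank-one segments. These form a path from one well to the other whose remaining points lie in $\St(SO(2)G_0)$. The path $[G',F]\cup[F,G]$ joins the two faces and avoids the wells, so the two paths intersect in the quotient. Thus $F$ lies on a rank-one segment from a well to a point of $\St(SO(2)G_0)$.
\end{proof}

We will describe area preserving maps by classical generating functions. Identify a symmetric matrix $H$ with $(p,q,r):=(H_{11},H_{12},H_{22})$, and for $q>0$ set
\begin{equation}\label{Phi}
\Phi(H):=\frac1q\begin{bmatrix}q^2-pr&r\\-p&1\end{bmatrix}.
\end{equation}
This is a diffeomorphism onto $\{F\in SL(2):F_{22}>0\}$, with inverse $(p,q,r)=(-F_{21},1,F_{12})/F_{22}$. If $S\in C^{1,1}(\R^2)$ and $\partial_{12}S\ge1/2$, then $X(z):=(z_1,\partial_1S(z))$ is a bi-Lipschitz map of $\R^2$. With $Y(z):=(\partial_2S(z),z_2)$, the chain rule gives
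\begin{equation}\label{generate}
\nabla(Y\circ X^{-1})=\Phi(\nabla^2S)\circ X^{-1}.
\end{equation}
For $F=\Phi(H)$ we have
\begin{equation}\label{chartm}
m_2(F)=1-\frac{1+r^2}{q^2},\qquad Fe_1\cdot Fe_2=r-p|Fe_2|^2.
\end{equation}

Finally, suppose that $W=\Phi(H_W)$ and $G=\Phi(H_G)$ are rank-one connected. If $We=Ge$, then $H_W$ and $H_G$ agree on the vector $(e\cdot e_1,We\cdot e_2)$. Hence $D:=H_G-H_W$ has rank one. The formula for $\Phi^{-1}$ gives
\begin{equation}\label{segment}
\Phi(H_W+\tau D)=(1-\lambda)W+\lambda G,\qquad\tau=\frac{\lambda G_{22}}{(1-\lambda)W_{22}+\lambda G_{22}}.
\end{equation}

\section{Compactness}\label{sec:compact}

The next result is a nonlinear version of Theorem 3.1 in \cite{St}. In place of Korn's inequality we use the estimate of Friesecke, James, and M\"uller \cite{FJM}. For every cube $q$ and $u\in H^1(q,\R^3)$, it provides $W\in SO(3)U_{\pm\gamma}$ with
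$$\|\nabla u-W\|_{L^2(q)}\lesssim\|\dist(\nabla u,SO(3)U_{\pm\gamma})\|_{L^2(q)}.$$

\begin{thm}\label{thm:compact}
Let $D$ be a cube and $\e_k\to0$. Suppose that $I_{\e_k}[u_k,c_k,D]\le C\e_k$ and $\|u_k\|_{L^2(D)}\le C$. Then a subsequence of $(u_k,c_k)$ converges in $L^2(D)$ to a pair $(u,c)$ with $c\in BV(D,\{\pm\gamma\})$, $u$ Lipschitz, and $\nabla u\in SO(3)U_c$ almost everywhere.
\end{thm}
\begin{proof}
The compactness theorem for the Modica--Mortola functional \cite{Mo} gives a subsequence with $c_k\to c\in BV(D,\{\pm\gamma\})$ in $L^2$. Hence $\dist(\nabla u_k,SO(3)U_c)\to0$ in $L^2$, and we may assume that $u_k\rightharpoonup u$ in $H^1$.

Let $x_0$ be a Lebesgue point of $c$ and $\nabla u$, and let $q\subset D$ be a cube centered at $x_0$. Apply the rigidity estimate to $u_k$ on $q$ and let $k\to\infty$. This gives $W_q\in SO(3)U_{c(x_0)}$ with
$$\int_q|\nabla u-W_q|^2\,dx\lesssim\int_q|c-c(x_0)|^2\,dx.$$
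Dividing by $|q|$ and shrinking $q$, we obtain $\nabla u(x_0)\in SO(3)U_{c(x_0)}$.
\end{proof}

The wells (\ref{wells}) have exactly two twin normals, $e_1$ and $e_2$. For these wells the theorem of Dolzmann and M\"uller \cite{DM} reads as follows.

\begin{thm}\label{thm:DM}
Let $D\subset\R^3$ be open, and let $u$ be Lipschitz with $\nabla u\in\K$ almost everywhere in $D$. If $\{\nabla u\in SO(3)U_\gamma\}$ has finite perimeter in $D$, then near each point $\nabla u$ depends only on $x_1$ or only on $x_2$.
\end{thm}

\begin{remark}\label{rmk:DM}
If $D$ is a cube, then $\partial_1u$ or $\partial_2u$ is constant. Indeed, the supports of $\partial_1\nabla u$ and $\partial_2\nabla u$ are disjoint. The first meets each section $D\cap\{x_1=a\}$ in a relatively open and closed set, so it is a union of such sections. Likewise the second is a union of sections $D\cap\{x_2=b\}$. Sections of different types intersect, so one of the supports is empty.
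\end{remark}

\section{Liminf bound}\label{sec:liminf}

The common axis of the wells keeps the deformation close to its boundary values. The following lemma is a quantitative form of an argument with minors from \cite{BJ}.

\begin{lem}\label{lem:axis}
If $F\in\K^{qc}$ and $u=Fx$ on $\partial\Omega$, then $\|u-Fx\|^2_{L^2(\Omega)}\lesssim I_\e[u,c,\Omega]$.
\end{lem}
\begin{proof}
After a rotation, $F=\operatorname{diag}(F',1)$. Extend $w:=u-Fx$ by zero, and write $\mathcal I:=I_\e[u,c,\Omega]$. For $\lambda>0$, Lipschitz truncation (see \cite[Section 6.6.3]{EG} and \cite[Appendix]{FJM}) gives a compactly supported $\tilde w$ with
$$|\nabla\tilde w|\lesssim\lambda,\qquad\|\nabla w-\nabla\tilde w\|_{L^2}^2\lesssim\int_{\{|\nabla w|>\lambda\}}|\nabla w|^2\,dx.$$
For a fixed large $\lambda$, the last integral is $\lesssim\mathcal I$.

Let $G:=F+\nabla\tilde w$. Minors are null Lagrangians, so
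$$\int_{\R^3}(Ge_3-e_3)\cdot((\cof G)e_3-e_3)\,dx=\int_{\R^3}\big(\det G-G_{33}-(\cof G)_{33}+1\big)\,dx=0.$$
Thus $\|\partial_3\tilde w\|_{L^2}\le\|Ge_3-(\cof G)e_3\|_{L^2}$. The map $M\mapsto Me_3-(\cof M)e_3$ is Lipschitz on bounded sets. It vanishes at $F$ and on every $SO(3)U_c$. Hence $\|\partial_3w\|_{L^2}^2\lesssim\mathcal I$, and the Poincar\'e inequality in $x_3$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:liminf}
Let $F\in\K^{qc}$ and $\e_k\to0$. Suppose that $u_k=Fx$ on $\partial\Omega$ and $I_{\e_k}[u_k,c_k,\Omega]\le M_k\e_k^{2/3}$. If $M_k$ is bounded, then $F\in\K^{(1)}$. If $M_k\to0$, then $F\in\K$.
\end{thm}
\begin{proof}
Fix $L\ge1$ and let $h_k:=\e_k^{1/3}$. For large $k$, the domain contains $\gtrsim(Lh_k)^{-3}$ disjoint cubes of side $Lh_k$. By Lemma \ref{lem:axis}, one of them, say $q_k=x_k+h_k(0,L)^3$, satisfies
$$I_{\e_k}[u_k,c_k,q_k]+\int_{q_k}|u_k-Fx|^2\,dx\lesssim M_kh_k^2(Lh_k)^3.$$
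On $D:=(0,L)^3$ define $\bar u_k(y):=(u_k(x_k+h_ky)-Fx_k)/h_k$ and $\bar c_k(y):=c_k(x_k+h_ky)$. With $\bar\e_k:=\e_k/h_k=h_k^2$, we have
$$I_{\bar\e_k}[\bar u_k,\bar c_k,D]\lesssim M_kL^3\bar\e_k,\qquad\int_D|\bar u_k-Fy|^2\,dy\lesssim M_kL^3.$$
Let $\bar u$ be a limit given by Theorem \ref{thm:compact}. If $M_k\to0$, then $\bar u=Fy$, and so $F\in\K$.

Suppose now that $M_k\le M$. By Remark \ref{rmk:DM}, $\partial_i\bar u$ is a constant vector $b$ for $i=1$ or $i=2$, and $|b|=|U_\gamma e_i|$. Integrating along lines parallel to $e_i$, we find
$$\frac{L^5}{12}|b-Fe_i|^2\le\int_D|\bar u-Fy|^2\,dy\lesssim ML^3.$$
Letting $L\to\infty$ shows that $|Fe_i|=|U_\gamma e_i|$ for some $i\in\{1,2\}$. That is, $F\in\K^{(1)}$.
\end{proof}

\section{Deformations with stress-free slices}\label{sec:slices}

In this section points of $\R^3$ are written $(x,t)$ or $(z,t)$, with $x,z\in\R^2$. Our goal is the following theorem.

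\begin{thm}\label{thm:slices}
For every $F\in\U$ there is $v\in H^1(\R^3,\R^2)$, vanishing outside $Q$, such that $F+\nabla_xv\in\K'$ almost everywhere in $Q$ and
\begin{equation}\label{modulus}
\int_{\R^3}|\nabla_xv(x+y,t)-\nabla_xv(x,t)|\,dx\,dt\le C_s|y|^s\qquad\text{for all }y\in\R^2,\ s\in(0,1).
\end{equation}
\end{thm}

It is essential that $\partial_tv\in L^2$ although $v$ vanishes at $t=0$ and $t=1$. The microstructure has to be created and removed as $t$ varies, with every slice remaining stress-free. We therefore work with cells that are allowed to move.

A \emph{box} of side $\rho$ is a set
\begin{equation}\label{box}
B=\{(x,t):(x-\pi(t),t-t_0)\in(0,\rho)^3\},
\end{equation}
where $\pi$ is a Lipschitz path. The \emph{speed} of $B$ is the Lipschitz constant of $\pi$.

A \emph{refinement} of $F\in\U$ consists of a Lipschitz map $w:\R^3\to\R^2$ vanishing outside $Q$ and countably many boxes $B_i$, of sides $\rho_i$, exhausting $Q$. We require that $F+\nabla_xw$ equal a constant $F_i\in\U$ on each $B_i$. We call $F_i$ the \emph{state} of $B_i$. The \emph{weight} of a set $\mathcal J$ of indices and the \emph{cost} of the refinement are
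$$\mathcal W_s(\mathcal J):=\sum_{i\in\mathcal J}\rho_i^{3-s}\alpha(F_i)^{1-s},\qquad\mathcal C_s:=\sum_i\rho_i^{3-s}|F_i-F|.$$
The \emph{speed} of the refinement is the supremum of $\|\partial_tw\|_\infty$ and the speeds of its boxes.

The proof has three steps.
\begin{itemize}[leftmargin=5em]
\item[\textbf{Step I}] A state in $\St(\{G\})$ is refined into states near $G$, together with a remainder of small weight. See Proposition \ref{prop:I}.
\item[\textbf{Step II}] States in a certain open set $\O\subset\U$ have refinements of arbitrarily small total weight. See Proposition \ref{prop:II}.
\item[\textbf{Step III}] By Lemma \ref{lem:star}, Step I leads from any state into $\O$. We iterate the two constructions.
\end{itemize}

\begin{remark}
The wells lie on the boundary of $\U$, so the error made by cutting off a laminate of pure phases generally leads out of $\overline\U$. We use cutoffs with exponential tails instead. Their errors are proportional to the remaining distance from $\partial\U$ and can be absorbed by it. Moreover, the weight of an exponential tail is comparable to that of its first layer.
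\end{remark}

Fix a smooth function $A:[0,\infty)\to[0,1]$ with $A(0)=0$ and $A(\tau)\ge\min\{\tau,1\}$. If $\tau>0$ satisfies $|\nabla^k\tau|\lesssim\ell^{-k}\tau$ for $k\le4$, then $A(\tau)\approx\min\{\tau,1\}$ satisfies the same bounds.

Two lemmas convert generating functions into refinements.

\begin{lem}\label{lem:quad}
Let $D\subset\R^3$ be a cube of side $\rho$, and let $g\in C^{1,1}(\overline D)$ with $|\nabla^2g|\le\delta$. There is $\tilde g$ with $|\nabla^2\tilde g|\lesssim\delta$ such that $\tilde g-g$, extended by zero, belongs to $C^{1,1}(\R^3)$. Moreover, $\tilde g$ is a quadratic polynomial on each member of a family of cubes exhausting $D$, whose sides satisfy $\sum_i\rho_i^{3-s}\lesssim_s\rho^{3-s}$.
\end{lem}
\begin{proof}
By scaling we take $\rho=\delta=1$. Extend $g$ to $\R^3$ with $|\nabla^2g|\lesssim1$. Let $\Xi:=\{e_1,e_2,e_3,(1,1,1),(1,2,3)\}$ and $b:=\frac12\sum_{\xi\in\Xi}\xi$. Let $M$ be the box spline of $\Xi$, that is, the density of $\sum_\xi\tau_\xi\xi$ with $\tau_\xi$ independent and uniform in $[0,1]$.

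Any three vectors of $\Xi$ are linearly independent. Hence $M$ is compactly supported, of class $C^{1,1}$, and quadratic on the cells cut out by finitely many planes. Also $\sum_{j\in\Z^3}l(j+b)M(\cdot-j)=l$ for every affine $l$; see \cite{BHR}. Furthermore
$$M(y)=\sum_ia_iM(2y-i),\qquad\text{where}\quad\sum_ia_iZ^i=8\prod_{\xi\in\Xi}\frac{1+Z^\xi}2.$$
At each $Z\in\{\pm1\}^3$ other than $(1,1,1)$, at least two factors of this product vanish. Therefore, on every residue class modulo $2\Z^3$,
\begin{equation}\label{mask}
\sum a_i=1,\qquad\sum a_i\,i=b.
\end{equation}

Define $g_k(y):=\sum_jg(2^{-k}(j+b))M(2^ky-j)$. Taylor's formula gives $|\nabla^m(g_k-g)|\lesssim2^{(m-2)k}$ for $m\le2$. Together with (\ref{mask}), it also gives
$$g_{k+1}-g_k=\sum_jd_{kj}M(2^{k+1}\cdot-j),\qquad|d_{kj}|\lesssim4^{-k}.$$
Let $\tilde g$ be $g_0$ plus those terms of these sums, for $k\ge0$, whose supports come within distance $2^{-k}$ of $\R^3\setminus D$.

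Near a point of $D$ at distance $d\approx2^{-k}$ from $\partial D$, the function $\tilde g$ equals $g_k$ plus a bounded number of terms of comparable scale. Thus $|\nabla^m(\tilde g-g)|\lesssim d^{2-m}$ for $m\le2$, which gives the asserted regularity. Each Whitney cube of $D$ splits into a bounded number of convex polyhedra on which $\tilde g$ is quadratic. We exhaust these by their own Whitney cubes and apply (\ref{whitney}) twice.
\end{proof}

\begin{lem}\label{lem:realize}
Let $F\in\U$ and $R\in SO(2)$ with $RF=\Phi(H_F)$. Let $Z_0:=P_0\times(0,1)$, where $P_0$ is a parallelogram. Let $\psi(z,t)$ vanish outside $Z_0$, with $\nabla_z\psi$ Lipschitz on $\R^3$ and $|\partial_t\nabla_z\psi|\le\Lambda$. Assume that $H:=H_F+\nabla_z^2\psi$ takes values in a fixed compact subset of $\{q\ge3/4\}$. Suppose that cubes $Q_k$, of sides $\bar\rho_k$, exhaust $Z_0$ and that
\begin{equation}\label{deltak}
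\osc_{Q_k}H+\bar\rho_k\sup_{Q_k}|\partial_tH|+\bar\rho_k^2\sup_{Q_k}|\partial_t^2H|\le\delta_k\le\delta,
\end{equation}
with $\delta$ sufficiently small. Then there are $w$ and boxes $B_i$ as in the definition of a refinement, with states $F_i\in SL(2)$, and an assignment $i\mapsto k(i)$ such that
\begin{enumerate}[label=\roman*)]
\item $RF_i=\Phi(H_i)$, where $|H_i-H|\lesssim\delta_{k(i)}$ on $Q_{k(i)}$;
\item $\sum_{k(i)=k}\rho_i^{3-s}\lesssim_s\bar\rho_k^{3-s}$ for each $k$;
\item the speed is $\lesssim\Lambda+\delta$.
\end{enumerate}
The constants are uniform for $P_0$ in a compact family.
\end{lem}
\begin{proof}
On $Q_k$, with center $(z_0,t_0)$, set
$$g_k(z,t):=\psi(z,t)-\psi(z_0,t)-\nabla_z\psi(z_0,t)\cdot(z-z_0)-\tfrac12\nabla_z^2\psi(z_0,t_0)(z-z_0)\cdot(z-z_0).$$
By Taylor's formula in $z$ and (\ref{deltak}), the full Hessian of $g_k$ in $(z,t)$ is $O(\delta_k)$. Apply Lemma \ref{lem:quad}, and let $\tilde\psi:=\psi+\sum_k(\tilde g_k-g_k)$. Then $|\nabla_z^2\tilde\psi-\nabla_z^2\psi|\lesssim\delta_k$ on $Q_k$, and $|\partial_t\nabla_z\tilde\psi|\lesssim\Lambda+\delta$. On each of the smaller cubes, $\nabla_z\tilde\psi$ is the sum of a linear function of $z$ and a function of $t$.

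Let $X_0$ be the linear map $X$ associated in (\ref{generate}) with $\frac12H_Fz\cdot z$, and let $Z:=X_0^{-1}((0,1)^2)\times(0,1)$. Use a Whitney decomposition in coordinates for which $Z_0$ is a cube. This exhausts $Z$ by translates of dilates $a_jZ_0$ with $\sum_ja_j^{3-s}\lesssim_s1$. Place a copy of $a_j^2\tilde\psi(\cdot/a_j)$ in each of them, and let $S$ be the sum of these copies and $\frac12H_Fz\cdot z$.

For each $t$, let $X_t,Y_t$ be the maps associated with $S(\cdot,t)$. Define
$$w(x,t):=R^TY_t(X_t^{-1}(x))-Fx.$$
The map $(z,t)\mapsto(X_t(z),t)$ is bi-Lipschitz and agrees with $(X_0z,t)$ outside $Z$. It therefore maps $Z$ onto $Q$, and $w$ vanishes outside $Q$. The chain rule gives $|\partial_tw|\lesssim\Lambda+\delta$, and (\ref{generate}) gives i).

On each of the smaller cubes, $X_t(z)=Lz+\pi(t)$, where $|L|+|L^{-1}|\lesssim1$ and $|\pi'|\lesssim\Lambda+\delta$. Exhaust the image of this cube under $(z,t)\mapsto(Lz,t)$ by Whitney cubes, and translate their slices by $\pi(t)$. This produces the boxes, and ii) follows from (\ref{whitney}).
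\end{proof}

\subsection*{Proof of Step I}

\begin{prop}\label{prop:I}
Let $\A\subset\U$ be compact. There are constants $T_0,C$ with the following property. Let $G\in\A$, $F\in\St(\{G\})$, and let $N\ge T\ge T_0$ be integers. Then $F$ has a refinement of speed at most $C\alpha(F)$, whose indices split into sets $\mathcal J'$ and $\mathcal J''$ such that
\begin{enumerate}[label=\roman*)]
\item $|F_i-G|\le C/T$ for $i\in\mathcal J'$;
\item for $i\in\mathcal J''$, we have $F_i\in\St(\{G_i\})$ with $|G_i-G|\le C/T$;
\item $\mathcal W_s(\mathcal J')+\mathcal C_s\lesssim_sN\alpha(F)^{1-s}$ and $\mathcal W_s(\mathcal J'')\lesssim_sT^2N^{s-1}\alpha(F)^{1-s}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $F$ lie on the rank-one segment from $W\in\K'$ to $G$. The second columns of the matrices on this segment form a segment in $\R^2$ at distance at least $(1+\gamma^2)^{-1/2}$ from the origin. After a rotation, their second components therefore lie in $[(1+\gamma^2)^{-1/2},1]$. By (\ref{segment}), we have $F=\Phi(H_F)$ with
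$$H_F=H_W+\mu D,\qquad\mu\approx\alpha(F),\qquad D=d\,n\otimes n,\qquad|n|=1,\quad|d|\approx1.$$

Let $\chi$ be the $1/N$-periodic indicator function of an interval of length $\mu/N$. Let $\sigma$ be the periodic function of mean zero with $\sigma''=d(\chi-\mu)$. Then $|\sigma'|\lesssim\mu/N$ and $|\sigma|\lesssim\mu/N^2$. Put $\ell:=T/N$ and $Z_0:=Q$. Denoting by $d_1,\dots,d_6$ the distances to the faces of $Q$, define
$$\theta:=A\Big(\sum_{j=1}^6e^{1-d_j/\ell}\Big),\qquad\psi(z,t):=(1-\theta(z,t))\,\sigma(n\cdot z).$$
The function $\psi$ vanishes near $\partial Q$, and $|\partial_t\nabla_z\psi|\lesssim\mu/T$. Evaluating $\chi$ at $n\cdot z$, we compute
\begin{equation}\label{HI}
H=H_W+\tau D+O(\theta\mu/T),\qquad\tau:=(1-\theta)\chi+\theta\mu\in[\theta\mu,1].
\end{equation}
Away from the jumps of $\chi$, we have $|\nabla H|+\ell|\partial_t^2H|\lesssim\theta(\chi+\mu)/\ell$.

Divide $Q$ into $N^3$ grid cubes. On each of them $\theta$ varies by a bounded factor. Cut each grid cube along the jumps of $\chi$, and let $Q_k$ be the Whitney cubes of the resulting convex pieces. Their sides are at most $\mu/N$ where $\chi=1$, and at most $1/N$ elsewhere. Thus (\ref{deltak}) holds with $\delta_k\lesssim\theta\mu/T$, where $\theta$ is evaluated at the center of $Q_k$.

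Apply Lemma \ref{lem:realize}. By (\ref{HI}) and (\ref{segment}), each state lies within $C\lambda/T$ of $(1-\lambda)W+\lambda G$ for some $\lambda\approx\tau$. Lemma \ref{lem:star} ii) shows that all states belong to $\U$ and have the property in ii). Also $\alpha(F_i)\lesssim\tau$. Let $\mathcal J'$ consist of the indices descending from cubes with $\chi=1$ and $\theta\le1/T$. For these $1-\tau\le1/T$, which gives i).

By (\ref{whitney}), a single grid cube contributes to $\sum\rho_i^{3-s}$ at most $C_sN^{s-3}\mu^{1-s}$ from $\{\chi=1\}$, and at most $C_sN^{s-3}$ from $\{\chi=0\}$. On $\{\chi=0\}$ we have $|F_i-F|\lesssim\mu$. Summing over the $N^3$ grid cubes proves the first estimate in iii).

For $i\in\mathcal J''$ we have $\alpha(F_i)\lesssim\theta\mu$ if $\chi=0$, and $\alpha(F_i)\lesssim1\le T\theta$ if $\chi=1$. The sum of $\theta^{1-s}$ over the grid cubes is $\lesssim_sN^3\ell=N^2T$. Hence
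$$\mathcal W_s(\mathcal J'')\lesssim_sN^{s-3}(T\mu)^{1-s}N^2T,$$
which proves the second estimate.
\end{proof}

\subsection*{Proof of Step II}

\begin{prop}\label{prop:II}
There are a nonempty, open, rotation invariant set $\O\subset\U$ and constants $\ell_0,C$ with the following property. For $F\in\O$ we have $\alpha(F)\ge1/C$, and for $\ell\le\ell_0$ there is a refinement of $F$ with speed at most $C/\ell$ such that
$$\min\{m_1(F_i),m_2(F_i)\}\ge\alpha(F_i)/C,\qquad\sum_i\rho_i^{3-s}\alpha(F_i)^{1-s}\lesssim_s\ell^{1-s},\qquad\mathcal C_s\lesssim_s\ell^{-s}.$$
\end{prop}

\begin{proof}
We first construct a finitely piecewise affine map with gradients in $\bigcup_cSO(2)U_c$, which is the zero set of the elastic part of $I_\e$ in the plane. We then round off its interfaces, and finally replace the intermediate values of $c$ by $\pm\gamma$.

\medskip\noindent\textbf{A solution with free order parameter.} Consider the pyramid
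$$\varphi_+(\xi_1,\xi_2):=\max\big\{0,\ \min\{1+4\xi_1-8\xi_2,\ 1-3\xi_1-\xi_2,\ 1+4\xi_1+6\xi_2\}\big\}.$$
Its apex is at the origin, and its support is the triangle with vertices $(-\frac14,0)$, $(\frac14,\frac14)$, $(\frac12,-\frac12)$. The integral $\int\varphi_+\,d\xi_2$ equals $\frac7{48}(1+4\xi_1)^2$ on $[-\frac14,0]$ and $\frac7{48}(2-4\xi_1)^2$ on $[\frac14,\frac12]$. On $[0,\frac14]$ it is a quadratic polynomial with equal values at the endpoints. It is therefore symmetric about $\xi_1=\frac18$. Consequently
$$\varphi(\xi):=\varphi_+(\xi_1,\xi_2)-\varphi_+(\tfrac14-\xi_1,-\tfrac12-\xi_2)$$
has zero integral on every vertical line.

The support of $\varphi$ is a parallelogram, made of five convex \emph{cells} on which $\varphi$ is affine. The two faces with gradient $(4,6)$ merge into one cell. Each of the gradients $(4,-8)$ and $(-3,-1)$ occurs on two triangles with disjoint closures. No edge is vertical, and all vertices lie on the lines $\xi_1\in\{-\frac14,0,\frac14,\frac12\}$, which bound three \emph{strips} of equal width. It follows that
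$$\Psi(\xi):=\int_{-\infty}^{\xi_2}\varphi(\xi_1,\tau)\,d\tau$$
is of class $C^{1,1}$ and is supported in the parallelogram. It is quadratic on each intersection of a cell with a strip.

For small $\omega>0$ let $\kappa:=\sqrt{1+\omega^2}-1$, and set
$$H_F:=\Big(p,\ 1+\frac{3\kappa}7,\ \frac\omega7\Big),\qquad\psi_0(z):=\frac7\omega\Psi\Big(\frac{\kappa z_1}7,\frac{\omega z_2}7\Big).$$
Denote the support of $\psi_0$ by $P$. From now on cells and strips are taken in the variable $z$. On the cells, the entries $(q,r)$ of $H_F+\nabla^2\psi_0$ take the three values
\begin{equation}\label{three}
(1+\kappa,-\omega),\qquad(1,0),\qquad(1+\kappa,\omega).
\end{equation}
These lie on the curve where the concave function $g(H):=q-\sqrt{1+r^2}$ vanishes. By (\ref{chartm}), $m_2\circ\Phi$ is a positive smooth multiple of $g$. Also $\partial_{11}\psi_0=O(\omega^3)$.

Let $\O$ be the set of all rotations of $\Phi(H_F)$ with $\omega_0/2<\omega<\omega_0$ and $|p|<\omega_0$. We have $m_2(\Phi(H_F))=\frac{20}{49}\omega^2+O(\omega^4)$, and $Fe_1\cdot Fe_2$ is strictly monotone in $p$. So $\O$ is open in $SL(2)$ if $\omega_0$ is small. We also take $\omega_0$ so small that $H_F+\nabla^2\psi_0$ has values in a ball about $(0,1,0)$ on whose double
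\begin{equation}\label{ball}
m_1\circ\Phi\ge\gamma^2/2,\qquad|r-p|\le\gamma/2,\qquad q\ge3/4.
\end{equation}
All constants below are uniform in $F\in\O$.

\medskip\noindent\textbf{Rounding the interfaces.} Let $\psi_\ell$ be the convolution of $\psi_0$, in the variable $z_2$ only, with $(2\ell)^{-1}e^{-|z_2|/\ell}$. Then $H_\ell:=H_F+\nabla^2\psi_\ell$ is an average of $H_F+\nabla^2\psi_0$ along vertical lines. For $z$ in a cell, let $d(z)$ be the vertical distance to the boundary of that cell. For $z\notin P$, let $d(z):=0$. We claim that, for small $\ell$,
\begin{equation}\label{margin}
g(H_\ell)\gtrsim e^{-d/\ell}.
\end{equation}

Let $\Theta_1,\Theta_2,\Theta_3$ be the weights of the values (\ref{three}) in the average. The remaining weight falls on $H_F$, where $g>0$. As a function of the weights, $g(H_\ell)$ is concave and nonnegative on a simplex, and it vanishes only where some $\Theta_j=1$. Hence $g(H_\ell)\gtrsim\min_j(1-\Theta_j)$.

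Distinct cells with the same value are at distance greater than a constant $d_0>0$. If $z$ lies in a cell with the $j$-th value, then the vertical segment of length $d_0$ beyond the nearest boundary point is free of that value. This gives $1-\Theta_j\gtrsim e^{-d/\ell}$. Otherwise, by convexity of the cells, one of the two vertical segments of length $d_0/2$ starting at $z$ is free of that value, and $1-\Theta_j\gtrsim1$. This proves (\ref{margin}).

At distance at least $L\ell$ from $P$, we have $|\nabla^k\psi_\ell|\lesssim\ell^{2-k}e^{-L/2}$ for $k\le2$, and also for $k=3$ inside the strips. Let $P_0$ be a concentric dilate of $P$ by a factor $1+CL\ell$. Choose a cutoff $\zeta$ supported in $P_0$ and equal to $1$ within distance $L\ell$ of $P$, with $|\nabla^k\zeta|\lesssim\ell^{-k}$. Fix $L$ so large that, where $\zeta\ne1$, the matrix $H_F+\nabla^2(\zeta\psi_\ell)$ stays in the above ball and has $g\ge g(H_F)/2$. Set
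$$\tau_0(t):=e^{1-t/\ell}+e^{1-(1-t)/\ell},\qquad\psi^0:=(1-A(\tau_0))\,\zeta\psi_\ell,\qquad H^0:=H_F+\nabla_z^2\psi^0$$
on $Z_0:=P_0\times(0,1)$.

Enumerate the nonempty intersections of cells with strips as $D_j$. Within its strip, $D_j$ is given by $f_j^-(z_1)<z_2<f_j^+(z_1)$ with $f_j^\pm$ affine. Let $H^j=(p_j,q_j,r_j)$ be the value of $H_F+\nabla^2\psi_0$ on $D_j$. Define $\tau:=1$ for $z\notin P$, and
$$\tau(z,t):=e^{-(z_2-f_j^-(z_1))/\ell}+e^{-(f_j^+(z_1)-z_2)/\ell}+\tau_0(t)\qquad\text{for }z\in D_j.$$
By (\ref{margin}), the concavity of $g$, and the form of the kernel, we have
\begin{equation}\label{H0}
g(H^0)\gtrsim\tau,\qquad|\nabla H^0|+\ell|\partial_t^2H^0|\lesssim\tau/\ell,\qquad|H^0-H^j|\lesssim\tau\ \text{ on }D_j.
\end{equation}
The derivative bounds hold away from the boundaries of the strips.

\medskip\noindent\textbf{Making the phase pure.} We use small constants $\beta,\beta'$, chosen in this order. Let $h\in[\beta'\ell/2,\beta'\ell]$ divide the width of the strips. By (\ref{chartm}), $\Phi(H^j)$ is a rotation of $U_{c_j}$ with $c_j:=r_j-p_j$, and $|c_j|\le\gamma/2$.

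Let $\sigma_j(z_1)$ be $h$-periodic with $\sigma_j''\in\{c_j-\gamma,c_j+\gamma\}$. In each period we use one value on a centered interval and the other on the rest, so that $\sigma_j''$ has mean zero. We can then arrange that $\sigma_j=\sigma_j'=0$ at the ends of the periods, and in particular on the boundaries of the strips. We have $|\sigma_j'|\lesssim h$ and $|\sigma_j|\lesssim h^2$. Define
$$a:=A(\tau/\beta),\qquad\psi:=\psi^0+\sum_j\mathbf 1_{D_j}(1-a)\sigma_j.$$
The factor $1-a$ vanishes where $\tau\ge\beta$. This includes neighborhoods of the upper and lower edges of $D_j$ and of $t\in\{0,1\}$. Hence $\nabla_z\psi$ is Lipschitz after extension by zero, and $|\partial_t\nabla_z\psi|\lesssim1/\ell$.

Cut $Z_0$ by a grid of side $h$ aligned with the strips, and then along the jumps of all $\sigma_j''$. Let $Q_k$ be the Whitney cubes of the resulting convex pieces. On each grid cube $\tau$ varies by a bounded factor. By (\ref{H0}), condition (\ref{deltak}) holds with $\delta_k\le C_\beta\beta'\tau$. The terms of $\nabla_z^2\psi$ containing derivatives of $a$ obey the same bound. Lemma \ref{lem:realize} therefore produces states which are rotations of $\Phi(\tilde H)$, where
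\begin{equation}\label{Htilde}
\tilde H=H^0+(1-a)\sigma_j''\,e_1\otimes e_1+O(C_\beta\beta'\tau).
\end{equation}
The middle term is absent where $\tau\ge\beta$.

The function $g$ does not depend on $p$. So for $\beta'$ small, (\ref{H0}) gives $m_2(\Phi(\tilde H))\approx\tau$. Where $\tau\ge\beta$, (\ref{ball}) gives $m_1(\Phi(\tilde H))\approx1$.

Where $\tau<\beta$, consider $\hat H:=H^j+(1-a)\sigma_j''e_1\otimes e_1$. The matrix $\Phi(\hat H)$ is a rotation of $U_c$ with $c=ac_j\pm(1-a)\gamma$. Thus
$$m_1(\Phi(\hat H))=\gamma^2-c^2\in[\gamma^2a/2,\,3\gamma^2a].$$
If $C_\beta\beta'\le1$, then (\ref{H0}) and (\ref{Htilde}) give $|\tilde H-\hat H|\le C\tau\le C\beta a$, with $C$ independent of $\beta$. For $\beta$ small we conclude that $m_1(\Phi(\tilde H))\approx a$.

With $\beta$ and $\beta'$ now fixed, every state satisfies $m_1\approx m_2\approx\tau$, and in particular lies in $\U$.

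It remains to sum. There are $\lesssim\ell^{-3}$ grid cubes, and each contributes $\lesssim_s\ell^{3-s}$ to $\sum\rho_i^{3-s}$. This bounds the cost. Let $\Sigma$ be the union of the top and bottom of $Z_0$ and the products of the edges of the cells with $(0,1)$. Then $\tau\lesssim e^{-\dist(\cdot,\Sigma)/\ell}$ on $Z_0$. Hence the sum of $\tau^{1-s}$ over the grid cubes is $\lesssim_s\ell^{-2}$, and the total weight is $\lesssim_s\ell^{1-s}$.
\end{proof}

\subsection*{Proof of Step III}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
For compact $\A\subset\U$, let $\A^\eta$ be its closed $\eta$-neighborhood in $SL(2)$. By Lemma \ref{lem:star} i) and iii), there is a compact $\A_3\subset\U$ whose star contains $F$ and all states produced by Proposition \ref{prop:II}.

By Lemma \ref{lem:star} ii) and iv), the sets $\St(\mathcal V)$, with $\mathcal V$ open and compactly contained in $\St(\O)$, form a directed open cover of $\U$. Similarly the sets $\St(\mathcal V)$, with $\mathcal V$ open and compactly contained in $\O$, cover $\St(\O)$. Hence there are compact sets $\A_2,\A_1\subset\U$ and $\eta>0$ such that
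\begin{equation}\label{chain}
\A_3^\eta\subset\St(\A_2),\qquad\A_2^\eta\subset\St(\A_1),\qquad\A_1^\eta\subset\O.
\end{equation}

We index the generations by $j\ge j_0$, with $j_0$ large, and set
$$T_j:=j^3,\qquad N_j:=2^j,\qquad\ell_j:=2^{-j^{3/2}},\qquad\eta_j:=\eta(1-1/j).$$
Generation $j$ consists of a Lipschitz map $v_j$ vanishing outside $Q$ and of boxes exhausting $Q$, on each of which $F+\nabla_xv_j$ is constant. Every box carries a type. A box of type $0$ has its state in $\O$. A box of type $k\in\{1,2,3\}$ has its state in $\St(\A_k^{\eta_j})$. We start with $v_{j_0}:=0$ and the single box $Q$, of type $3$.

To pass to generation $j+1$, consider a box $B$ as in (\ref{box}) with state $F_B$. Choose a refinement $w$ of $F_B$, and add to $v_j$ the function
\begin{equation}\label{insert}
\rho\,w\Big(\frac{x-\pi(t)}\rho,\frac{t-t_0}\rho\Big).
\end{equation}
The boxes of the refinement become boxes inside $B$. Their sides are multiplied by $\rho$, and their speeds increase by at most the speed of $B$.

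If $B$ has type $0$, we use Proposition \ref{prop:II} with $\ell=\ell_j$, and the new boxes have type $3$. If $B$ has type $k\ge1$, we use Proposition \ref{prop:I} with $\A=\A_k^\eta$, $T=T_j$, and $N=N_j$. Since $C/T_j\le\eta_{j+1}-\eta_j$, the boxes from $\mathcal J''$ have type $k$. By (\ref{chain}), those from $\mathcal J'$ have type $k-1$.

Fix $s\in(0,1)$. Let $X_k(j)$ be the sum of $\rho^{3-s}\alpha(F_B)^{1-s}$ over the boxes of type $k$ in generation $j$, and set
$$V_j:=\sum_{k=0}^3N_j^{2k}X_k(j).$$
The two propositions and $N_{j+1}=2N_j$ give
$$V_{j+1}\le C_s\big(T_j^2N_j^{s-1}+N_j^{-1}+N_j^6\ell_j^{1-s}\big)V_j.$$
For large $j$, the factor on the right is at most $2^{-(1-s)j/2}$. Therefore
\begin{equation}\label{decay}
V_j\lesssim_s2^{-(1-s)j^2/8}.
\end{equation}

Each refinement used in generation $j$ has cost $\lesssim_s\ell_j^{-1}\alpha(F_B)^{1-s}$ and speed $\lesssim\ell_j^{-1}\alpha(F_B)$. In particular, all boxes of generation $j$ have speed $\lesssim j/\ell_j$. For any refinement, $\|\nabla_xw\|_{L^2}^2\lesssim\mathcal C_s$. Differentiating (\ref{insert}) in $x$ and $t$ and summing over the boxes, we obtain
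$$\|\nabla(v_{j+1}-v_j)\|_{L^2}^2\lesssim_sj^2\ell_j^{-4}V_j.$$
By (\ref{decay}), $v_j$ converges in $H^1$ to a map $v$ vanishing outside $Q$. Moreover $\int_Q\alpha(F+\nabla_xv_j)\lesssim V_j\to0$. By (\ref{alpha}), $F+\nabla_xv\in\K'$ almost everywhere in $Q$.

Finally, a box of side $\rho$ satisfies, regardless of its speed,
$$\int|\mathbf 1_B(x+y,t)-\mathbf 1_B(x,t)|\,dx\,dt\lesssim\rho^2\min\{\rho,|y|\}\le\rho^{3-s}|y|^s.$$
Thus the left side of (\ref{modulus}), with $v_{j+1}-v_j$ in place of $v$, is $\lesssim_s\ell_j^{-1}V_j|y|^s$. Summing in $j$ and using (\ref{decay}) proves (\ref{modulus}).
\end{proof}

\section{Limsup bound}\label{sec:limsup}

We construct competitors on a cube and mollify them. We then paste rescaled copies into the Whitney cubes of $\Omega$. In the next lemma $x=(x',x'')\in\R^3$, where $x'$ consists of the first one or the first two coordinates.

\begin{lem}\label{lem:mollify}
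Let $0<\e<1$, $a\ge\e$, and $F\in\K^{qc}$. Let $v\in H^1(\R^3,\R^3)$ vanish outside $Q$ and satisfy
$$\int_Q\dist^2(F+\nabla v,\K)\,dx+\|\nabla''v\|_{L^2}^2+\sup_{|y'|\le\e}\|\nabla'v(\cdot+y')-\nabla'v\|_{L^2}^2\le a.$$
Then there is $v_\e\in C_c^\infty((-\e,1+\e)^3,\R^3)$ with $E_\e[Fx+v_\e,(-\e,1+\e)^3]\lesssim a$.
\end{lem}
\begin{proof}
Let $g$ be the mollification of $\nabla'v$ at scale $\e$ in the variables $x'$ alone. Then $\|g-\nabla'v\|_{L^2}^2\le a$. Moving the derivative $\nabla'$ onto the kernel gives $\e^2\|\nabla''g\|_{L^2}^2\lesssim\|\nabla''v\|_{L^2}^2\le a$. It follows that
$$\|\nabla v(\cdot+y)-\nabla v\|_{L^2}^2\lesssim a\qquad\text{for all }y\in\R^3\text{ with }|y|\le\e.$$
The mollification $v_\e$ of $v$ at scale $\e/2$ in all variables therefore satisfies
$$\|\nabla v_\e-\nabla v\|_{L^2}^2+\e^2\|\nabla^2v_\e\|_{L^2}^2\lesssim a.$$
The part of the enlarged cube outside $Q$ has volume $\lesssim\e$.
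\end{proof}

\begin{thm}\label{thm:limsup}
Let $F\in\K^{qc}\setminus\K$. Let $\sigma=2/3$ if $F\in\K^{(1)}$, and let $\sigma\in(0,2/3)$ otherwise. For $\e\in(0,1)$ there is $u\in Fx+C_c^\infty(\Omega,\R^3)$ with $E_\e[u,\Omega]\le C_\sigma\e^\sigma$.
\end{thm}
\begin{proof}
We may assume that $F=\operatorname{diag}(F',1)$. We first find $v$ as in Lemma \ref{lem:mollify} with $a\lesssim\e^\sigma$. Below, $1/h$ is an integer.

\medskip\noindent\textbf{Case 1, $\boldsymbol{F'\in\U}$:} Take $x'=(x_1,x_2)$, and let $\bar v$ be given by Theorem \ref{thm:slices} for $F'$. Define
$$v(x):=\sum_{j\in\{0,\dots,1/h-1\}^2}\big(h\,\bar v(x'/h-j,x_3),\,0\big).$$
In $Q$ we have $\dist(F+\nabla v,\K)\le|\partial_3v|$, and $\|\partial_3v\|_{L^2}^2=h^2\|\partial_t\bar v\|_{L^2}^2$. Since $\nabla'v$ is bounded, (\ref{modulus}) gives
$$\|\nabla'v(\cdot+y')-\nabla'v\|_{L^2}^2\lesssim_s(|y'|/h)^s.$$
Thus we may take $a\lesssim_sh^2+(\e/h)^s$. Choose $s\in(0,1)$ with $2s/(2+s)=\sigma$, and then $h\approx\e^{s/(2+s)}$.

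\medskip\noindent\textbf{Case 2, $\boldsymbol{F\in\K^{(1)}}$:} We use the branching construction of \cite{KM}. By (\ref{swap}) and a rotation, we may assume that $F=U_c$ with $|c|<\gamma$. Let $\lambda:=(\gamma+c)/(2\gamma)$. For $\theta\in[0,1]$, let $b_\theta$ be the $1$-periodic function with $b_\theta(0)=0$ whose slope is $\gamma-c$ on
$$\Big(0,\frac\lambda2\Big)\cup\Big(\frac\lambda2+\frac{\theta(1-\lambda)}2,\ \lambda+\frac{\theta(1-\lambda)}2\Big)$$
and $-\gamma-c$ on the rest of $(0,1)$. Then $|\partial_\theta b_\theta|\lesssim1$ and $b_1(y)=b_0(2y)/2$.

Take $x'=x_1$, and let $d$ be the distance from $x''$ to the boundary of $(0,1)^2$. Write $\frac23\log_2(1/d)=k+\theta$ with $k\in\Z$ and $\theta\in[0,1)$. On $Q$ set
$$v(x):=h2^{-k}b_\theta(2^kx_1/h)\,e_2.$$
This map is continuous and vanishes on $\partial Q$. It satisfies $\dist(F+\nabla v,\K)\le|\nabla''v|\lesssim hd^{-1/3}$. On each line parallel to $e_1$, the function $\partial_1v$ has $\lesssim h^{-1}d^{-2/3}$ jumps. Since $d^{-2/3}$ is integrable, we may take $a\lesssim h^2+\e/h$. We choose $h\approx\e^{1/3}$.

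\medskip\noindent\textbf{General domains:} By Lemma \ref{lem:mollify} and scaling, a cube of side $\rho\ge4\e$ admits a smooth, compactly supported perturbation of $Fx$ with energy $\lesssim\rho^3(\e/\rho)^\sigma$. On smaller cubes, $Fx$ itself obeys this bound. We use these maps on the Whitney cubes of $\Omega$, only finitely many of which have side at least $4\e$. The total energy is $\lesssim\e^\sigma\sum_k\rho_k^{3-\sigma}$, and this sum is finite.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainPF}]
Theorem \ref{thm:liminf} gives the lower bounds for $I_\e$, and Theorem \ref{thm:limsup} gives the upper bounds for $E_\e$. Lemma \ref{lem:compare} transfers each of these bounds to the other functional.
\end{proof}

\end{document}
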